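# Parity of the spin structure and components of strata in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kontsevich and Zorich used flat geometry to classify the components of the strata of Abelian differentials over $\mathbb C$. We give a purely algebraic proof of their theorem and extend it to every algebraically closed field.

The irreducible components are the same in all characteristics, but the connected components are not. In genus $g$ and odd characteristic $p<g$, the parity of the spin structure is the only invariant of a connected component. In characteristic $2$ every stratum is connected. We also give a formula for the multiplicity of each component.

## 1 Introduction

Over the complex numbers, a connected component of a stratum of Abelian differentials is determined by two invariants: hyperellipticity and the parity of the spin structure. This is the theorem of Kontsevich and Zorich [KZ]. Lanneau [La1] showed that the second invariant gives no information on strata of quadratic differentials, whose components were determined in [La2, CM]. Boissy [Bo] treated meromorphic differentials, and Apisa and Aygun [AA] recently completed the classification for complex $k$-differentials.

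Strata are defined over $\mathbb Z$, but all these proofs use the flat metric at some point. The proof in [AA] comes closest to avoiding it, and still needs the existence of Euclidean cylinders. Chen and Yu have asked for a purely algebraic proof [CY, Problem 3.1]. To our knowledge, no classification was known in positive characteristic. The analogous questions for moduli of curves, Hurwitz spaces and Severi varieties are the subject of [DM, Fu, CHT].

In this paper we classify the irreducible and the connected components of the strata of holomorphic Abelian differentials in every characteristic. The complex theorem is not used.

### 1.1 Background

We work over an algebraically closed field $k$ of characteristic $p\ge0$. We write $[N]_p$ for the largest power of $p$ dividing $N$, with $[N]_0=1$.

**Strata.** Let $\mu=(m_1,\dots,m_n)$ be integers with sum $2g-2$, and suppose that $\chi=2g-2+n$ is positive. For a pointed curve $(C,z_1,\dots,z_n)$ put $D=\sum m_iz_i$. The stratum $\mathcal P(\mu)\subset\mathcal M_{g,n}$ is the closed substack on which $K_C(-D)$ is trivial. Its points carry a differential $\omega$ with divisor $D$, unique up to a scalar.

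We call $\mu$ *holomorphic* if all $m_i\ge0$, and *even* if all $m_i$ are even. Exponents denote repeated entries. An unqualified *component* is an irreducible component. Its *multiplicity* is the length of the stratum at its generic point.

**Hyperelliptic loci.** We denote by $H(2g-2)$ the locus of hyperelliptic curves with a marked Weierstrass point, and by $H(g-1,g-1)$ the locus of hyperelliptic curves with a marked conjugate pair. In every characteristic they are irreducible, of dimensions $2g-1$ and $2g$.

**Spin structures.** If $\mu$ is even, $D/2$ is a spin structure, and its parity is $h^0(C,D/2)$ modulo $2$. The parity is locally constant when $p\ne2$ [Mu]. On the hyperelliptic loci, $h^0(D/2)=\lfloor (g+1)/2\rfloor$.

### 1.2 Formulation of the results

In the three theorems below, $g\ge2$ and all $m_i$ are positive.

**Theorem 1.1.** *In every characteristic, $\mathcal P(\mu)$ has pure dimension $2g-2+n$. Its irreducible components are the following, and they are distinct:*

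1. *$H(\mu)$, if $\mu=(2g-2)$ or $(g-1,g-1)$;*
2. *a component $P_1(\mu)$, if $g\ge3$;*
3. *a component $P_2(\mu)$, if $g\geq4$ and $\mu$ is even.*

*For even $\mu$, the general point of $P_r(\mu)$ has $h^0(D/2)=r$.*

**Theorem 1.2.** *The multiplicity of $H(\mu)$ is $[(g-1)!]_p$. The multiplicity of $P_1(\mu)$ is $1$, and that of $P_2(\mu)$ is $[2]_p$.*

**Theorem 1.3.**

1. *If $p=0$ or $p\ge g$, then $\mathcal P(\mu)$ is smooth, and the components of Theorem 1.1 are its connected components.*
2. *If $2<p<g$, then $\mathcal P(\mu)$ is connected unless $\mu$ is even. For even $\mu$ it has exactly two connected components, distinguished by the parity of the spin structure.*
3. *If $p=2$, then $\mathcal P(\mu)$ is connected.*

Thus the Kontsevich–Zorich list of connected components in genus $g$ remains valid in characteristic $p>0$ exactly when $p\ge g$.

### 1.3 Deformations in positive characteristic

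Two examples show what can go wrong. On a hyperelliptic curve of genus $4$ with Weierstrass point $z$, the space $H^0(6z)$ is spanned by $1,x,x^2,x^3$. The equations of $\mathcal P(6)$ say that these functions deform with the curve. In characteristic $3$, the function $x^3$ always deforms to first order. Hence the stratum is non-reduced along $H(6)$.

Next, the residue of $dz/z^a(z-1)^b$ at $0$ is $\pm\binom{a+b-2}{a-1}$, which can vanish modulo $p$. So the residue conditions that describe the boundary over $\mathbb C$ [BCGGM] can become vacuous.

Our proof uses no global residue condition. As in [KZ, Bo, AA], it proceeds by merging and splitting zeros. We record degenerations by the twisted differentials of [FP, BCGGM]. To produce them we use a relation between $\psi$-classes, familiar over $\mathbb C$ from [BSSZ, Sa, CSS] and used by Chen [Ch] to exclude complete curves in meromorphic strata. Applied to one component at a time, this relation replaces the existence of cylinders. A count of multiplicities then controls the non-reduced components.

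Section 2 collects general facts. In Section 3 we compute dimensions and study the boundary. Section 4 constructs the components and proves Theorem 1.2. The classification is completed in Section 5, and the Appendix gives arithmetic applications.

## 2 Equations and degenerations of strata

We write $\psi_i$ for the class of the cotangent line at $z_i$. The next two results hold in every characteristic.

**Theorem** (Keel [Ke, Theorem 0.4 and §4]). *The class $\psi_i$ is nef on $\overline{\mathcal M}_{g,n}$, and it is big on every subvariety meeting $\mathcal M_{g,n}$.*

**Theorem** (Diaz, Looijenga [Lo]). *For $g\ge2$, a complete subvariety of $\mathcal M_g$ has dimension at most $g-2$.*

The fibres of $\mathcal M_{g,n}\to\mathcal M_{g,1}$ are affine. So for $g\geq 1$, a complete subvariety of $\mathcal M_{g,n}$ has dimension at most $g-1$.

### 2.1 Local equations

The following computation is standard in characteristic zero; see [Po].

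**Lemma 2.1.** *Locally, $\mathcal P(\mu)$ is defined in $\mathcal M_{g,n}$ by $g$ equations. If $\mu$ is holomorphic, $g-1$ equations suffice. The tangent space then has dimension $\chi$ for $p=0$, and $\chi+h^0(\lfloor D/p\rfloor)-1$ for $p>0$.*

*Proof.* Let $R$ be the complete local ring of $\mathcal M_{g,n}$ at a point of the stratum. The cohomology of $\mathcal O(D)$ is computed, after any base change, by a map
$$F\colon R^g\longrightarrow R$$
with entries in the maximal ideal. Its transpose computes the cohomology of $K(-D)$. Hence the entries of $F$ generate the ideal of the stratum. If $\mu$ is holomorphic, the constant function $1$ gives a basis vector in the kernel of $F$.

The obstruction to extending $f\in H^0(D)$ along a tangent vector $\xi\in H^1(T_C(-\sum z_i))$ is $\langle\xi,\omega\,df\rangle$. So the conormal space is $\omega\cdot dH^0(D)$. The kernel of $d$ consists of the constants if $p=0$, and otherwise of the $p$-th powers of elements of $H^0(\lfloor D/p\rfloor)$. ∎

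### 2.2 Twisted graphs

**Lemma 2.2.** *Let $R$ be a complete normal Noetherian local domain with fraction field $L$. Let $t\neq0$ lie in the maximal ideal, and put $A=R[[x,y]]/(xy-t)$. Every unit $f$ of $A\otimes_RL$ has the form $c\,x^\kappa u$, with $c\in L^*$, $u\in A^*$ and a unique $\kappa\in\mathbb Z$.*

*Proof.* The ring $A$ consists of the series $\sum_{j\in\mathbb Z}a_jx^j$ with $a_j\in R$ and $a_{-j}\in t^jR$ for $j\ge0$. Write $f=\sum a_jx^j$ and $f^{-1}=\sum b_jx^j$, with coefficients in $L$. Let $v$ be the valuation at a prime of height one.

If $v(t)=0$, Gauss's lemma gives $\min v(a_j)+\min v(b_j)=0$. If $v(t)>0$, then $f$ is invertible on the annulus $0<v(x)<v(t)$. One of its terms therefore strictly dominates the others on the whole annulus, and the term of opposite index dominates in $f^{-1}$.

In both cases $v(a_jb_{-j})\ge0$, so all the products $a_jb_{-j}$ lie in $R$. Their sum is $1$, so some $a_\kappa b_{-\kappa}$ is a unit. This $\kappa$ realizes the minimum for every $v$ of the first kind, and is the dominant index for every $v$ of the second kind. By normality, $f/(a_\kappa x^\kappa)$ and $f^{-1}/(b_{-\kappa}x^{-\kappa})$ belong to $A$. Their product is a unit. ∎

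Let $Z$ be a component of a stratum. Choose a normal projective variety $\tilde Z$ with a finite surjective map to the closure of $Z$ in the stack $\overline{\mathcal M}_{g,n}$. It carries a stable curve, with a differential $\omega$ on the generic fibre.

A *boundary divisor* of $Z$ is a prime divisor of $\tilde Z$ over which the curve is singular. A *degeneration* of $Z$ is a stable curve over a discrete valuation ring whose generic fibre lies in $Z$.

**Construction** (Twisted graph). Let $s$ be a geometric point of $\tilde Z$. Near a node of the fibre over $s$, Lemma 2.2 gives
$$\omega=c\,x^\kappa u\,\frac{dx}{x}.\tag{1}$$
Exchanging the branches if necessary, we take $\kappa\ge0$, and call it the *twist*. We assign the order $\kappa-1$ to the branch with coordinate $x$, and the order $-\kappa-1$ to the other. If $\kappa>0$, these branches are called *upper* and *lower*.

The dual graph with these data is the *twisted graph* $\Gamma_s$. Each vertex $v$ has a signature $\mu_v$, listing the orders at its marked points and nodal branches. A degeneration has a twisted graph defined in the same way.

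We use four properties.

* **(G1)** The normalization of the component $v$ lies in $\mathcal P(\mu_v)$, and $\sum_v\chi(\mu_v)=\chi$. Loops have twist $0$.
* **(G2)** Passing to a more general point of $\tilde Z$ contracts some edges and preserves the other twists.
* **(G3)** Every edge of $\Gamma_s$ survives in the graph of some boundary divisor through $s$.
* **(G4)** Under a specialization in $\tilde Z$ along a discrete valuation ring, each vertex is replaced by the twisted graph of its own degeneration.

For (G1), pull back to a discrete valuation ring dominating the local ring at $s$. After division by a scalar, $\omega$ restricts to a non-zero differential on the component $v$, and (1) gives its orders at the nodes. We call the valuation of this scalar the *depth* of $v$. The depth increases by $\kappa\operatorname{val}(t)$ from an upper branch to the lower one, so loops have twist $0$.

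Properties (G2) and (G4) hold because $x^\kappa u\,dx/x$ describes the limit differentials, up to scalars, on all nearby fibres. For (G3), take a component of the locus $t=0$.

## 3 Dimension and boundary of a component

### 3.1 Existence of simple degenerations

**Proposition 3.1.** *Every component $Z$ of $\mathcal P(\mu)$ has dimension $\chi$ if $\mu$ is holomorphic, and $\chi-1$ otherwise.*

*Suppose that $\chi\ge2$ and $m_i<0\le m_j$. Then $Z$ has a boundary divisor with exactly two vertices. The upper one contains $z_i$. The lower one is rational, has three special points, and contains $z_j$.*

*Proof.* Lemma 2.1 gives the lower bounds on $d=\dim Z$. We prove the rest by induction on $\chi$.

Suppose first that $\mu$ is not holomorphic and that $d\ge1$. Since $\chi>0$, there are indices with $m_i<0\le m_j$. The ratio of the leading coefficients of $\omega$ at $z_j$ and $z_i$ is a rational section of a line bundle on $\tilde Z$. Its divisor gives the relation
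$$(m_j+1)\psi_j+(-m_i-1)\psi_i=\sum_\Delta\big(h_\Delta(z_j)-h_\Delta(z_i)\big)\,\Delta .\tag{2}$$
Here $\Delta$ runs over the boundary divisors, and $h_\Delta(z)$ is the depth along $\Delta$ of the vertex containing $z$.

Intersect (2) with $\psi_i^{d-1}$. The left side is positive, because $\psi_i$ and $\psi_j$ are nef and big. Hence some $\Delta$ satisfies
$$h_\Delta(z_j)>h_\Delta(z_i),\qquad \psi_i^{d-1}\cdot\Delta>0 .$$

Let $v$ be the vertex containing $z_i$. On $\Delta$, the class $\psi_i$ is pulled back from the moduli space of $v$. So $v$ alone varies with $d-1$ moduli. Its signature is not holomorphic, and there is another vertex. By induction,
$$d-1\le\chi(\mu_v)-1\le\chi-2 .$$
Thus $d=\chi-1$, and there is just one other vertex, with $\chi=1$. That vertex contains $z_j$ and a node, so it is rational with three special points.

Now let $\mu$ be holomorphic. Then $d\ge\chi>g-1$, so $Z$ is not complete and has a boundary divisor. At least one vertex of its graph is non-holomorphic, since the two orders at a node add up to $-2$. Adding the dimensions of the strata $\mathcal P(\mu_v)$ gives $d-1\le\chi-1$. ∎

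The last inequality is an equality, which gives the following.

**Corollary 3.2.** *A boundary divisor of a component of a holomorphic stratum has exactly one non-holomorphic vertex. It dominates a product of components of the strata $\mathcal P(\mu_v)$.*

Suppose that such a divisor has two vertices and no loops. Let $U$ be the upper, holomorphic component and $V$ the lower one. We then say that $Z$ *has the divisor* $(U\mid V)$.

**Proposition 3.3.** *Every component $Z$ of a holomorphic stratum with $g\ge2$ has a divisor $(U\mid V)$ in which $V$ is rational with three special points.*

*Proof.* We first show, by induction on $\chi$ and allowing $g=1$, that $Z$ has a boundary divisor with a single vertex.

Take a boundary divisor with as few vertices as possible, and suppose that it has a holomorphic vertex. By Corollary 3.2 and induction, we can degenerate this vertex so that it acquires a loop and remains irreducible. The resulting graph has two non-holomorphic vertices. By (G3), the new loop survives on some boundary divisor. By Corollary 3.2, that divisor has fewer vertices, a contradiction.

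The normalizations of the curves in a one-vertex divisor fill out a component of $\mathcal P(\mu,-1,\dots,-1)$. Apply Proposition 3.1 to this component, with $z_i$ a pole and $z_j=z_1$.

The poles come in pairs with opposite residues, so the two poles of a pair have equal depth. The lower vertex has no room for both, and therefore contains neither. Gluing the poles again gives a point of $\tilde Z$ whose graph has two vertices. Apply (G3) to an edge joining them. This edge has positive twist and cannot become a loop, so the divisor obtained has the same two vertices. By Corollary 3.2 its upper vertex is holomorphic. ∎

We call this divisor a *merge* if it has one edge, and a *split* if it has two.

### 3.2 Regrouping

The next lemma passes from one boundary divisor to another within a single irreducible component. It requires no smoothness.

**Lemma 3.4.** *Suppose that $Z$ has the divisor $(U\mid V)$. Replace $U$ or $V$ by a degeneration with two vertices. Assume that the resulting graph has three vertices $T,M,B$ and no loops, that all twists are positive, and that the edges go down from $T$ to $M$, from $M$ to $B$, and possibly from $T$ to $B$. Then $Z$ has divisors*
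$$(T\mid M\cup B)\qquad\text{and}\qquad(T\cup M\mid B),$$
*where a union means that the edges between the two vertices are contracted.*

*Proof.* By Corollary 3.2 and (G4), the three-vertex graph occurs at a point of $\tilde Z$.

Apply (G3) to an edge from $T$ to $M$. In the resulting divisor, $T$ and $M$ lie in different vertices, and the one containing $M$ is non-holomorphic. It must also contain $B$, since otherwise there would be a second non-holomorphic vertex.

Next apply (G3) to an edge from $M$ to $B$. The vertex containing $B$ is non-holomorphic. The one containing $M$ is therefore holomorphic, and must contain $T$. ∎

We call these operations *regrouping downwards* and *regrouping upwards*.

Adding an entry $0$ to $\mu$ adds a free marked point and does not change the set of components. In a degeneration, a free point can be placed on any vertex. We keep the names of components when free points are added.

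### 3.3 Smoothing

The local model below is a simple case of the resolution of the Abel–Jacobi map in [Ho].

**Lemma 3.5.** *Let $\mu$ be holomorphic. Let $\Gamma$ be a twisted graph without loops, with an upper vertex of signature $\mu'$ and a lower vertex of signature $\mu''$. Assume that $\Gamma$ has one edge, or that all its twists equal $1$. Let $U$ and $V$ be components of $\mathcal P(\mu')$ and $\mathcal P(\mu'')$.*

1. *Some component of $\mathcal P(\mu)$ has the divisor $(U\mid V)$. The sum of the multiplicities of all such components is at most $\operatorname{mult}U\cdot\operatorname{mult}V$.*
2. *Suppose that only one component $Z$ has this divisor, and that $Z$ has no divisor $(U'\mid V')\neq(U\mid V)$ with graph $\Gamma$. If $U\times V$ meets another component of $\mathcal P(\mu')\times\mathcal P(\mu'')$, then $Z$ meets another component of $\mathcal P(\mu)$.*

*Proof.* Let $\kappa$ be the common twist. Take a chart of $\overline{\mathcal M}_{g,n}$ at a curve with graph $\Gamma$, with node parameters $t_1,\dots,t_l$. Pass to the smooth space on which
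$$t_1=t,\qquad t_e=u_et,\quad u_e\in\mathbb G_m\quad(e\ge2).$$
Every degeneration with twisted graph $\Gamma$ lifts to this space, since its node parameters have equal valuations.

The total space of the curve is now smooth. Over $t=0$ it has two components, the upper one $T$ and the lower one $B$. The line bundle
$$N=K(-D-\kappa B),$$
where $K$ is the relative dualizing sheaf, has degree zero on every component of every fibre. Let $\mathcal Z$ be the closed subscheme on which $N$ is trivial. Where $t\neq0$, it is $\mathcal P(\mu)$.

The canonical section of $\mathcal O(D+\kappa B)$ is non-zero on every fibre. As in Lemma 2.1, it follows that $\mathcal Z$ is locally defined by $g-1$ equations.

Over $t=0$, triviality of $N$ on $T$ and on $B$ defines the strata $\mathcal P(\mu')$ and $\mathcal P(\mu'')$. Changing $u_e$ multiplies the gluing of $N$ at the corresponding node by $u_e^{\pm1}$. The remaining conditions therefore determine the $u_e$, and locally
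$$\mathcal Z\cap\{t=0\}\cong\mathcal P(\mu')\times\mathcal P(\mu'')\tag{3}$$
as schemes.

The right side has dimension $\chi-1$. So $\mathcal Z$ is a local complete intersection of pure dimension $\chi$, on which $t$ is not a zero divisor. At the generic point of $U\times V$, the length of (3) is the sum of the multiplicities of the branches of $\mathcal Z$, each weighted by the order of $t$. This proves (1).

For (2), work at a point where $U\times V$ meets another component of (3). Some branches of $\mathcal Z$ at this point belong to $Z$, and some do not. A Cohen–Macaulay scheme is locally connected in codimension one [Ha]. Hence a branch of the first kind meets one of the second kind in codimension one. By hypothesis they share no component of (3), so they meet where $t\ne0$. ∎

### 3.4 Strata in genus one

Let $g=1$ and $\mu\ne0$. Let $\delta$ be the greatest common divisor of the $m_i$, and put $A=D/\delta$.

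The class of $A$ defines a smooth map from $\mathcal M_{1,n}$ to the universal elliptic curve. Its fibres are open subsets of translates of $E^{n-2}$. They are non-empty, except over the origin when $\mu$ has only two non-zero entries. The stratum is the preimage of the $\delta$-torsion.

Let $G_1$ be the locus $A\sim0$. For even $\delta$, let $G_2$ be the closure of the locus where $A$ has order $2$. Each is a component when it is non-empty. Indeed, elliptic curves with a point of order $2$ form an irreducible family, given by $y^2+axy=x^3+bx^2+cx$.

**Lemma 3.6.**

1. *We have $\operatorname{mult}G_1=[\delta]_p$ and $\operatorname{mult}G_2\le[\delta/2]_p$.*
2. *Divide the marked points into an upper and a lower set. Write the sum of the orders in the lower set as $\kappa_1+\kappa_2$, with both terms positive. There is a degeneration to two rational curves carrying these sets and joined by edges of twists $\kappa_1,\kappa_2$. On its generic fibre, $A$ has order $\delta/\gcd(\delta,\kappa_1)$.*
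3. *Every component of $\mathcal P(m,-m)$ other than $G_2$ has a degeneration with such a graph and with $\kappa_1\ne\kappa_2$.*

*Proof.* (1) On an ordinary elliptic curve, each geometric point of $E[\delta]$ has length $[\delta]_p$. For $p=2$, the point of order $2$ is inseparable over $\mathcal M_{1,1}$, since on the Tate curve it is $q^{1/2}$. This divides its multiplicity by $2$.

(2) Put $\theta=\kappa_2/(\kappa_1+\kappa_2)$. On the Tate curve $\mathbb G_m/q^{\mathbb Z}$, place the upper points at distinct constants $c_i$ and the lower points at distinct $c_iq^\theta$. Rescale the lower constants so that $\prod c_i^{m_i/\delta}=1$. Then $A=q^{\kappa_2/\delta}$, which has the stated order. The two edges have lengths $\theta$ and $1-\theta$, so their twists are $\kappa_1$ and $\kappa_2$.

(3) On such a component $2A\ne0$ generically. The pairs $(E,2A)$ therefore fill out a component of the same stratum. By Proposition 3.1, there is a degeneration to a Tate curve on which $2A$ does not reduce to the identity component. Then $\operatorname{val}(A)/\operatorname{val}(q)\notin\frac12\mathbb Z$. The two edges have different lengths, hence different twists. ∎

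## 4 Hyperelliptic components and spin components

By Proposition 3.1, the two hyperelliptic loci are components. We set $H(0)=\mathcal M_{1,1}$.

### 4.1 Multiplicity of the hyperelliptic components

**Proposition 4.1.** *Let $g\ge2$. Both hyperelliptic components have multiplicity $e_g=[(g-1)!]_p$. Moreover:*

1. *$H(2g-2)$ is the only component with the one-edge divisor $(H(2g-4)\mid G_2)$, where $G_2\subset\mathcal P(2g-2,2-2g)$;*
2. *$H(g-1,g-1)$ is the only component with the merge $(H(2g-2)\mid\mathcal M_{0,3})$.*

*Neither has any other divisor $(U\mid V)$ with the same graph.*

*Proof.* To obtain the second divisor, let the marked points approach a Weierstrass point. To obtain the first, mark the point at infinity and let $\varepsilon$ tend to $0$ in
$$y^2=(x-1)(x-a)\prod_{i=1}^{2g-1}(x-\varepsilon\xi_i)\qquad(p\ne2),$$
$$y^2+y=x+\frac a{x-\varepsilon}+\sum_{i=1}^{g-1}\frac{\varepsilon^2a_i}{x-\varepsilon^2\xi_i}\qquad(p=2).$$
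The elliptic component appears in the coordinate $x$. The component of genus $g-1$ appears in the coordinate $x/\varepsilon$ or $x/\varepsilon^2$ respectively. In the second case one first absorbs the constant $a/\varepsilon$ into $y$.

The hyperelliptic involution extends to any stable limit and acts as $-1$ on its Jacobian. For these two graphs it fixes the node. This proves the last assertion.

We next bound the multiplicity from below. Use the notation of Lemma 2.1 at a general point of $H(\mu)$. Let $I\subset R$ be the ideal of the reduced component, and write $D=(g-1)D_1$. Over $R/I$ there is a section $x$ of $\mathcal O(D_1)$ such that $1,x,\dots,x^{g-1}$ is a basis of the sections of $\mathcal O(D)$.

Let $1\le j\le g-1$ and $q=[j]_p$. Lift the section $x^{j/q}$ locally on the curve over $R$. These lifts agree modulo $I$, so their $q$-th powers agree modulo $I^q$. Thus $x^j$ extends to a section of $\mathcal O(D)$ over $R/I^q$.

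In a suitable basis of $R^g$, the equations of the stratum therefore satisfy
$$F_j\in I^{[j]_p},\qquad 1\le j\le g-1 .$$
They form a system of parameters in the regular local ring $R_I$. The colength of such a system is at least the product of the orders [Ma, Theorem 14.9]. Hence the multiplicity is at least $e_g$.

Now argue by induction on $g$, starting from $e_1=1$. By Lemmas 3.5 and 3.6, the components having the first divisor have total multiplicity at most $e_{g-1}[g-1]_p=e_g$. So $H(2g-2)$ is the only one, and its multiplicity is $e_g$. The same argument then applies to the second divisor. ∎

### 4.2 The components $P_1$ and $P_2$

Let $g\ge2$ and let all $m_i$ be positive. Let $\Gamma_0$ be the graph with two vertices of genus one, joined by $g-1$ edges of twist $1$, with all marked points on the lower vertex.

The upper stratum is $\mathcal M_{1,g-1}$. The lower one is $\mathcal P(\mu,(-2)^{g-1})$, for which $\delta=2$ if $\mu$ is even and $\delta=1$ otherwise. Its components are $V_1=G_\delta$ and, if $\mu$ is even and $g\ge3$, also $V_2=G_1$.

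**Proposition 4.2.** *Exactly one component $P_r(\mu)$ has the divisor $(\mathcal M_{1,g-1}\mid V_r)$. Its multiplicity is $[r]_p$. For even $\mu$, its general point has $h^0(D/2)=r$. It equals $H(\mu)$ if and only if $g=r+1$.*

*Proof.* Existence follows from Lemma 3.5. By Lemma 3.6, the total multiplicity of such components is at most $[r]_p$. This proves the first two assertions unless $r=p=2$.

Let $\mu$ be even, and take a degeneration to a general point of the divisor. After a base change, the nodes have equations $xy=\tau^2$. Blow up the ideals $(x,y,\tau)$. The divisor $\tau=0$ is then a sum of Cartier divisors $T+R+B$, where $R$ is supported on the exceptional curves.

Normalize $\omega$ to have divisor $D+R+2B$, and put $\vartheta=\mathcal O(D/2+B)$. This bundle is trivial on the upper curve, has degree $1$ on each exceptional curve, and restricts to $\mathcal O(A)$ on the lower curve. On the special fibre we get
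$$h^0(\vartheta)=1+h^0(A)=r .$$
By semicontinuity, $1\le h^0(D/2)\le r$ on the generic fibre. This settles $r=1$.

The special fibre, with $\vartheta$, is a stable spin curve. In characteristic zero, parity is constant in families of stable spin curves, by Cornalba's extension [Co] of Mumford's argument. This settles $r=2$ for $p=0$.

For $r=2$ and $p>0$, form the scheme $\mathcal Z$ of Lemma 3.5 over the Witt vectors of $k$. The locus $\mathcal M_{1,g-1}\times G_1$ is smooth over this ring. Take the component of the generic fibre of $\mathcal Z$ that contains it. The special fibre of its closure has pure dimension $\chi$, so it includes a component having our divisor. On this component $h^0(D/2)\ge2$ by semicontinuity, and hence generically $h^0(D/2)=2$.

If $p=2$, Lemma 2.1 shows that this component is non-reduced. It therefore has multiplicity $2$ and is the only component with this divisor.

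For $g=2$, both strata consist of their hyperelliptic loci. For $g=3$ the hyperelliptic signatures are even, and $H(\mu)$ is characterized by $h^0(D/2)=2$. For $g\ge4$, a limit of hyperelliptic involutions would act on the upper elliptic curve as $z\mapsto c-z$ and preserve a set of $g-1\ge3$ general points. This is impossible. ∎

Propositions 4.1 and 4.2 prove Theorem 1.2. We call $P_1$ and $P_2$ the *standard* components.

## 5 Classification of the components

### 5.1 Recognition of the standard components

For $r=1,2$, let $\Gamma_r$ be the two-vertex graph whose lower vertex is rational and carries all the marked points, and whose upper vertex has the following genus and signature:

| Graph | Upper genus | Upper signature |
|---|---|---|
| $\Gamma_1$ | $1$ | $(0^g)$ |
| $\Gamma_2$ | $2$ | $(1,1,0^{g-3})$ |

**Lemma 5.1.** *The component $P_r$ has a divisor with graph $\Gamma_r$. A component having a divisor with graph $\Gamma_0$, $\Gamma_1$ or $\Gamma_2$ is standard.*

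*Proof.* Degenerate $V_r$ by Lemma 3.6(2), with $r$ double poles in the upper set and $\kappa_1=\kappa_2=r$. Regrouping upwards gives $\Gamma_r$.

For $\Gamma_0$, the second assertion is Proposition 4.2. Given $\Gamma_1$, let two special points of the upper curve collide and regroup downwards. This gives $\Gamma_0$.

Given $\Gamma_2$, recall that $\mathcal P(1,1)=P_1(1,1)$. By the first assertion, the upper curve degenerates to an elliptic curve above a rational curve of signature $(1,1,-2,-2)$. Put the free points on the elliptic curve. Regrouping downwards again gives $\Gamma_0$. ∎

**Lemma 5.2.** *Suppose that $Z$ has a divisor $(U\mid V)$ with $V$ rational and with one or two edges. If $U$ is a component $P_1$, or a component $P_2$ of genus at least $4$, then $Z$ is standard.*

*Proof.* Degenerate $U=P_r$ to the graph $\Gamma_r$, with all its special points on the lower vertex, and regroup downwards. If there was one edge, we obtain $\Gamma_r$. If there were two edges and $r=1$, we obtain $\Gamma_0$.

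In the remaining case $g\ge5$. The upper vertex has signature $(1,1,0^{g-4})$. The lower one has genus one and signature $(\mu,-3,-3,(-2)^{g-4})$. Here $\delta=1$, so the lower stratum is irreducible. Degenerate it with one double pole in the upper set and $\kappa_1=\kappa_2=1$. Regrouping upwards gives $\Gamma_2$. ∎

### 5.2 Irreducible components

*Proof of Theorem 1.1.* It remains to show that every component $Z$ is standard or hyperelliptic. The idea is to start from a merge or a split. If its upper component is standard, Lemma 5.2 applies. If it is hyperelliptic, we move any asymmetry of the lower vertex into the upper one. When there is no asymmetry, Proposition 4.1 applies.

We use induction on $g$, and for fixed $g$ on the number of zeros. The case $g=2$ is clear, so let $g\ge3$. The induction hypothesis and Lemma 5.2 give the following criterion.

$(*)$ *The component $Z$ is standard if it has a divisor $(U\mid V)$ with at most two edges, where $V$ is rational and $U$ either has genus $2$ or is not a hyperelliptic component.*

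We also note that for $h\geq3$, the component $H(2h-2)$ has a split whose two twists equal $h-1$. To see this, degenerate $G_2$ in Proposition 4.1(1) with $\kappa_1=\kappa_2=h-1$, and regroup upwards. We call this the *equal split*.

By Proposition 3.3, $Z$ has a merge or a split $(U\mid V)$. By $(*)$, we may assume that $U$ is hyperelliptic of genus at least $3$. One of three cases then occurs.

**Case 1.** *There are two edges, and one of them has twist $1$.* In this case we allow $V$ to be any rational vertex.

We have $g\ge4$, and the edge of twist $1$ ends at a free point of $U$. If $U$ has more than one other special point, let them all collide at a Weierstrass point and regroup downwards. We obtain a divisor with upper component $H(2g-4,0)$ and rational lower vertex.

Apply the equal split to the upper component, keeping the free point on top, and regroup downwards. The lower vertex is still rational. There are now three edges, of twists $g-2$, $g-2$ and $1$.

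On the lower curve, let the ends of the last two edges collide. This creates a middle vertex of signature $(1-g,\,-2,\,g-1)$. Regrouping upwards gives a divisor with two edges, rational lower vertex, and upper signature $(g-3,\,g-1)$. This signature has no hyperelliptic component, so $Z$ is standard by $(*)$.

**Case 2.** *The divisor is a split, and both twists exceed $1$.*

Then $U=H(g-2,g-2)$ and $\mu=(2g-2)$. Merge the two zeros of $U$ and regroup downwards. We obtain a divisor $(H(2g-4)\mid W)$, where $W$ is a component of the genus one stratum $\mathcal P(2g-2,2-2g)$.

If $W=G_2$, then $Z$ is hyperelliptic by Proposition 4.1. Otherwise apply Lemma 3.6(3) and regroup upwards. This gives a split with upper signature $(a,b)$, where $a\ne b$. Its upper component can be hyperelliptic only if $a$ or $b$ is zero. So $Z$ is standard, by $(*)$ or by Case 1.

**Case 3.** *The divisor is a merge.*

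If $U=H(g-1,g-1)$, merge its two zeros and regroup downwards. Thus we may assume that $U=H(2g-2)$ and that all $n\ge2$ marked points lie on a rational lower vertex.

If $\mu=(g-1,g-1)$, then $Z$ is hyperelliptic by Proposition 4.1. Otherwise some marked point $z$ has order $b$ with $1\le b\le g-2$.

Apply the equal split to $U$ and regroup downwards. The lower vertex is now rational, of signature $(\mu,-g,-g)$. Let $z$ collide with one of its poles. This creates a middle vertex of signature $(b,\,-g,\,g-2-b)$.

Regrouping upwards gives a divisor with two edges, rational lower vertex, and upper signature
$$(b,\ g-2-b,\ g-2).$$
The last two entries belong to the nodes. The upper component can be hyperelliptic only if $g-2-b=0$. So $Z$ is standard, by $(*)$ or by Case 1.

This completes the induction. The distinctness of the components and the values of $h^0(D/2)$ are given by Proposition 4.2. ∎

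### 5.3 Connected components

*Proof of Theorem 1.3.* If $p\ge g$, the divisor $\lfloor D/p\rfloor$ is effective of degree at most $1$, so it has $h^0=1$. Part (1) follows from Lemma 2.1 and Theorem 1.1.

Suppose that $p=2$, that $g\ge3$ and that $\mu$ is even. Over a supersingular elliptic curve, the point of order $2$ specializes to the origin. Hence $V_1$ meets $V_2$. Near a point of their intersection, the scheme $\mathcal Z$ of Lemma 3.5 for the graph $\Gamma_0$ has only branches belonging to $P_1$ and $P_2$. The proof of Lemma 3.5(2) therefore shows that $P_1$ meets $P_2$.

We now claim that $H(2g-2)$ meets another component whenever $0<p<g$.

Consider first $g=p+1$. For $p=2$ we have just proved this, since $H(4)=P_2(4)$. For odd $p$, consider the genus one stratum $\mathcal P(2p,-2p)$. Over a supersingular curve, points of order $2p$ specialize to points of order $2$. So $G_2$ meets another component, and the claim follows from Proposition 4.1(1) and Lemma 3.5(2).

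For $g>p+1$, the upper component $H(2g-4)$ meets another component by induction, and the same two results apply. This proves the claim. Proposition 4.1(2) and Lemma 3.5(2) then give the same conclusion for $H(g-1,g-1)$.

Thus, for $0<p<g$, every connected component contains $P_1$ or $P_2$. These two meet when $p=2$. When $p$ is odd, they lie in different connected components because their parities differ. Finally, the strata of genus $2$ are irreducible. This proves (2) and (3). ∎

## Appendix: Arithmetic applications

### A.1 Lifting to characteristic zero

**Corollary A.1.** *Every stratum, holomorphic or not, is a flat local complete intersection over $\mathbb Z$. In particular, a curve with a differential in characteristic $p$ lifts to characteristic zero with the same orders of zeros and poles.*

*Proof.* The equations of Lemma 2.1 are available over $\mathbb Z$. By Proposition 3.1 they form a regular sequence on every fibre of $\mathcal M_{g,n}$. This gives flatness, and hence lifts over finite extensions of the Witt vectors. ∎

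**Corollary A.2.** *Let $2<p<g$. Every point of $H(\mu)$ in characteristic $p$ is the reduction of a point of a non-hyperelliptic component of $\mathcal P(\mu)$ in characteristic zero.*

*Proof.* The stratum is flat over $\mathbb Z$ with smooth generic fibre, so it is reduced. Suppose that no other component of the generic fibre specializes to the given point. Near that point the stratum would equal the hyperelliptic locus, which is smooth over $\mathbb Z[1/2]$. This contradicts Theorem 1.2. ∎

### A.2 Differentials over finite fields

Let $c(\mu)\in\{1,2,3\}$ be the number of components listed in Theorem 1.1. Each is characterized by a Galois-invariant property, so each is defined over the prime field. The Lang–Weil estimate gives the following.

**Corollary A.3.** *Let $g\ge2$ and let all $m_i$ be positive. For every prime power $q$,*
$$\sum_{(C,z)\in\mathcal P(\mu)(\mathbb F_q)}\frac1{|\operatorname{Aut}(C,z)|}=c(\mu)\,q^{2g-2+n}\left(1+O(q^{-1/2})\right),$$
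*where the implied constant depends only on $\mu$.*

## References

[AA] P. Apisa, J. Aygun, *Components of strata of $k$-differentials and their orbit closures*, arXiv:2604.26177.

[BCGGM] M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky, M. Möller, *Compactification of strata of Abelian differentials*, Duke Math. J. 167 (2018).

[Bo] C. Boissy, *Connected components of the strata of the moduli space of meromorphic differentials*, Comment. Math. Helv. 90 (2015).

[BSSZ] A. Buryak, S. Shadrin, L. Spitz, D. Zvonkine, *Integrals of $\psi$-classes over double ramification cycles*, Amer. J. Math. 137 (2015).

[Ch] D. Chen, *Affine geometry of strata of differentials*, J. Inst. Math. Jussieu 18 (2019).

[CHT] K. Christ, X. He, I. Tyomkin, *On the Severi problem in arbitrary characteristic*, Publ. Math. IHÉS 137 (2023).

[CM] D. Chen, M. Möller, *Quadratic differentials in low genus: exceptional and non-varying strata*, Ann. Sci. Éc. Norm. Supér. 47 (2014).

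[Co] M. Cornalba, *Moduli of curves and theta-characteristics*, in: Lectures on Riemann Surfaces, World Scientific (1989).

[CSS] M. Costantini, A. Sauvaget, J. Schmitt, *Integrals of $\psi$-classes on twisted double ramification cycles and spaces of differentials*, arXiv:2112.04238.

[CY] D. Chen, F. Yu, *An algebro-geometric perspective on the topology of moduli spaces of differentials*, arXiv:2601.13127.

[DM] P. Deligne, D. Mumford, *The irreducibility of the space of curves of given genus*, Publ. Math. IHÉS 36 (1969).

[FP] G. Farkas, R. Pandharipande, *The moduli space of twisted canonical divisors*, J. Inst. Math. Jussieu 17 (2018).

[Fu] W. Fulton, *Hurwitz schemes and irreducibility of moduli of algebraic curves*, Ann. of Math. 90 (1969).

[Ha] R. Hartshorne, *Complete intersections and connectedness*, Amer. J. Math. 84 (1962).

[Ho] D. Holmes, *Extending the double ramification cycle by resolving the Abel–Jacobi map*, J. Inst. Math. Jussieu 20 (2021).

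[Ke] S. Keel, *Basepoint freeness for nef and big line bundles in positive characteristic*, Ann. of Math. 149 (1999).

[KZ] M. Kontsevich, A. Zorich, *Connected components of the moduli spaces of Abelian differentials with prescribed singularities*, Invent. Math. 153 (2003).

[La1] E. Lanneau, *Parity of the spin structure defined by a quadratic differential*, Geom. Topol. 8 (2004).

[La2] E. Lanneau, *Connected components of the strata of the moduli spaces of quadratic differentials*, Ann. Sci. Éc. Norm. Supér. 41 (2008).

[Lo] E. Looijenga, *On the tautological ring of $\mathcal M_g$*, Invent. Math. 121 (1995).

[Ma] H. Matsumura, *Commutative Ring Theory*, Cambridge University Press (1986).

[Mu] D. Mumford, *Theta characteristics of an algebraic curve*, Ann. Sci. Éc. Norm. Supér. 4 (1971).

[Po] A. Polishchuk, *Moduli spaces of curves with effective $r$-spin structures*, Contemp. Math. 403 (2006).

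[Sa] A. Sauvaget, *Cohomology classes of strata of differentials*, Geom. Topol. 23 (2019).
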